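\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ep}{\epsilon}
\newcommand{\mods}[1]{\mathfrak{M}_{\mathrm{#1}>0}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title[Ricci positive metrics on 5-manifolds]{Moduli spaces of Ricci positive metrics on 5-manifolds with cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable 5-manifold with finite cyclic fundamental group and spin universal cover. We show that $M$ admits a metric of positive Ricci curvature. Except possibly when $M$ is spin and $|\pi_1(M)|\le2$, the moduli space of such metrics has infinitely many components. The metrics are built from paths of Ricci positive metrics on 4-manifolds and are distinguished by $\eta$ invariants.
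\end{abstract}

\maketitle

For a closed manifold $M$, let $\mods{Ric}(M)$ be the space of metrics of positive Ricci curvature modulo diffeomorphisms, and define $\mods{scal}(M)$ likewise for scalar curvature. Index theory provides invariants which separate components of both spaces. For scalar curvature, surgery supplies metrics on which these invariants differ. No comparable surgery theorem is known for Ricci curvature, so examples have had to come from manifolds with a special structure. We show that in dimension five, with cyclic fundamental group, no such structure is needed.

\begin{main}\label{A}
Let $M^5$ be a closed connected orientable manifold with $\pi_1(M)=\Z_n$ and spin universal cover. If $n\ge3$, or if $n=2$ and $M$ is not spin, then $\mods{Ric}(M)$ has infinitely many path components.
\end{main}

\noindent Infinitely many of these components stay distinct in $\mods{scal}(M)$. Two special cases are the following.

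\begin{cor*}
$\mods{Ric}(M^5)$ has infinitely many path components if
\begin{itemize}
\item[1)] $M$ is homotopy equivalent to a lens space $S^5/\Z_n$ with $n\ge2$; or
\item[2)] $M$ is a principal circle bundle over a closed simply connected 4-manifold $B$ with first Chern class $nd$, where $d$ is primitive, and either $n\ge2$ and $w_2(B)=d \bmod 2$, or $n\ge3$ and $B$ is spin.
\end{itemize}
\end{cor*}

\noindent The main theorem of Goodman \cite{Go} is the case of 2) with $n=2$ and $B=\#^a\C P^2\#^b\overline{\C P^2}$, $a+b\ge2$.

Theorem \ref{A} does not assume that $M$ has a Ricci positive metric. Existence is part of the conclusion, and it holds for every $n$.

\begin{main}\label{B}
Every closed connected orientable 5-manifold with finite cyclic fundamental group and spin universal cover admits a metric of positive Ricci curvature. In particular, every closed simply connected spin 5-manifold does.
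\end{main}

We place these results among earlier ones. Manifolds for which $\mods{Ric}$ has infinitely many components were first found in dimension seven by Kreck and Stolz \cite{KS}. Later examples in dimensions $4k+3$ include homotopy spheres \cite{Wr} and lens spaces \cite{Bu}. In dimension five, besides the circle bundles of \cite{Go}, there are the homotopy $\R P^5$'s of Dessai and Gonz\'alez-\'Alvaro \cite{DG}, the quotients of $S^2\times S^3$ of Wermelinger \cite{We} and Goodman and Wermelinger \cite{GW}, and Dessai's recent quotients of boundaries of equivariant plumbings \cite{De}. These are all quotients by free involutions. We know of no earlier five dimensional example with fundamental group of odd order.

For scalar curvature, Botvinnik and Gilkey \cite{BG} gave a criterion for infinitely many components in terms of the lifts of the deck transformations to the spin structure. For orientable 5-manifolds with finite cyclic fundamental group, their criterion is exactly the hypothesis of Theorem \ref{A}. We prove nothing about the number of components in the excluded cases, which include $S^5$. Nor do we treat non-cyclic groups.

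Boyer and Galicki \cite{BoG} asked which simply connected 5-manifolds admit positive Ricci curvature. Those with torsion free homology do, by Sha and Yang \cite{SY}, and \cite{BoG} gives examples with torsion. Reiser and Tripaldi \cite{RT} obtained the weaker condition of positive Bakry--\'Emery Ricci curvature on all the spin ones. Theorem \ref{B} answers the question in the spin case.

Here is an outline of the proofs. We join two disc bundles over 3-manifolds by a neck, whose cross sections form a path of Ricci positive metrics on a 4-manifold $Z$. For most of the path $Z$ has a circle action with short orbits. We can then cut holes in the orbit space and move them freely. Near a fixed point of a torus action we can also pass from one circle action to another. Moving a hole over which the circle bundle is nontrivial produces every bordism class, and a loop with nonzero $\eta$ invariant. Moving the other holes performs surgery on an arbitrary link of 2-spheres, which lets us prescribe the diffeomorphism type.

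Several ingredients have precedents. Gluing Schwarzschild metrics along short circles goes back to Anderson \cite{An}. Our necks are a variant of the cones with varying cross section of Colding and Naber \cite{CN}, used in the way Perelman \cite{Pe} uses his necks. Ricci positive paths realizing mapping classes appear in work of Bru\`e, Naber and Semola \cite{BNS}, and surgery on links was used for weaker curvature conditions in \cite{CW} and \cite{RT}.

Section \ref{links} reduces the topology to a problem about links. Section \ref{eta} treats $\eta$ invariants and bordism. In Section \ref{paths} we state two geometric theorems and deduce Theorems \ref{A} and \ref{B} from them. Section \ref{metrics} proves the geometric theorems.

\section{Surgery on 5-manifolds with $\pi_1=\Z_n$}\label{links}

Let $G=\Z_n$ with generator $\tau$, and let $M$ be as in Theorem \ref{B}. Put $\varepsilon=1$ if $n$ is even and $M$ is spin, and $\varepsilon=-1$ otherwise. Then $\tau$ has a lift $\hat\tau$ to the spin structure of $\tilde M$ with $\hat\tau^n=\varepsilon$. We fix $n$ and $\varepsilon$. A \emph{$\hat G$-manifold} is a compact spin manifold with an orientation preserving $G$ action and such a lift. Let $\Omega$ be the bordism group of closed free $\hat G$-manifolds of dimension five.

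A \emph{link} in $M$ is a finite collection of disjoint oriented embedded 2-spheres. Their normal bundles are trivial because $\tilde M$ is spin. The trivializations are unique because $\pi_2(SO(3))=0$.

\begin{lem}\label{surgery}
Let $N_0,N_1$ be simply connected and represent the same element of $\Omega$. Then $N_1/G$ is obtained from $N_0/G$ by surgery on a link.
\end{lem}

\begin{proof}
Let $V$ be the quotient of a bordism. By surgery we may assume that $V$ is connected with $\pi_1(V)=G$. Handle trading then leaves only handles of index $2,3,4$. Each 2-handle is attached along a null-homotopic circle. Since $\tilde V$ is spin, its effect is a connected sum with $S^2\times S^3$, which is also the effect of surgery on an unknotted 2-sphere. Dually, each 4-handle removes a summand $S^2\times S^3$, and so does surgery on $S^2\times\{pt\}$. Thus a sequence of surgeries on 2-spheres leads from $N_0/G$ to $N_1/G$. By general position they can be performed simultaneously.
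\end{proof}

Suppose that each component $\Lambda_i$ of a link is joined by a homotopy to the component $\Sigma_i$ of a second link. In general position the tracks are immersed copies of $S^2\times I$ in $M\times I$. Counting double points as in \cite[Chapter 5]{Wa} gives intersection numbers $\lambda_{ij}\in\Z[G]$ for $i<j$, and self-intersection numbers $\mu_i$. We take $\mu_i$ in the quotient of $\Z[G]$ by the additive subgroup generated by $1$ and all $u+u^{-1}$, $u\in G$.

\begin{lem}\label{whitney}
a) If all $\lambda_{ij}$ and $\mu_i$ vanish, then the two links are isotopic.

b) Let $\Lambda$ be a link with $k_0$ components, and let $\Sigma_i$ be an embedded sphere homotopic to $\Lambda_i$. For all large $k\equiv k_0\bmod2$ there is a $k$-component link $\Lambda'$ giving the same manifold by surgery, such that $\Lambda_i'$ is homotopic with $\mu_i=0$ to $\Sigma_i$ for $i\le k_0$, and is unknotted for $i>k_0$.
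\end{lem}

\begin{proof}
a) After adding local double points to correct the coefficients of $1$, the Whitney trick \cite[Theorem 5.2]{Wa} makes the tracks disjoint and embedded. Concordance implies isotopy in codimension at least three \cite{Hu}.

b) Add a Hopf link $(S,S')$ contained in a ball. Slide $\Lambda_i$ over $S$ and over $S'$, along arcs which differ by $u\in G$. Neither step changes the result of surgery. The new $i$th component is homotopic to $\Lambda_i$ by shrinking the two added spheres. This homotopy has one double point, which contributes $\pm u$ according to the orientation of $S'$. Repeat until every $\mu_i$ vanishes, and add further Hopf links to reach $k$ components.
\end{proof}

\section{$\eta$ invariants}\label{eta}

Let $N^5$ be a closed free $\hat G$-manifold with an invariant metric and Dirac operator $D$. Using equivariant $\eta$ invariants, define a function of $j\in\Z$ by
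\[\xi(N)(j)=\tfrac12\left(\eta_{\hat\tau^j}(D)+\operatorname{tr}(\hat\tau^j|\ker D)\right).\]
Write $t^m$ for the function $j\mapsto e^{2\pi imj/n}$. Then $\xi(N)=\sum_m\xi_m(N)t^m$. Here $m$ runs, modulo $n$, over $\Z$ if $\varepsilon=1$ and over $\frac12+\Z$ if $\varepsilon=-1$. The real numbers $\xi_m$ are reduced $\eta$ invariants of spin$^c$ Dirac operators on $N/G$ with flat connections. Let $E(N)$ be the class of $\xi(N)$ modulo integer combinations of these $t^m$.

Suppose that $N$ bounds a $\hat G$-manifold $V^6$, not necessarily free. The equivariant index theorem \cite{APS,Do} says that $\xi(N)(j)$ is the Atiyah--Singer integral over the fixed set of $\tau^j$, minus the equivariant index. When $n$ divides $j$, that integral is $\int_V\hat A=0$. So $E(N)$ is given by the fixed point formula, and $E$ is a homomorphism on $\Omega$. For a free bordism with positive scalar curvature and product collars the index vanishes too. Hence $\xi$ itself is invariant under such bordisms, and in particular along paths of metrics of positive scalar curvature.

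\begin{lem}\label{moduli}
Suppose that some $\xi_m(N)$ is unbounded as $N$ ranges over simply connected free $\hat G$-manifolds with $\Ric>0$ and $N/G$ diffeomorphic to $M$. Then these metrics represent infinitely many components of $\mods{scal}(M)$, and hence of $\mods{Ric}(M)$.
\end{lem}

\begin{proof}
There are finitely many choices of orientation, generator of $\pi_1(M)$ and lift. The maximum of $|\xi_m|$ over these choices is a locally constant, diffeomorphism invariant function of a metric of positive scalar curvature. It descends to a locally constant function on the moduli space.
\end{proof}

Put $[y]=t^{y/2}-t^{-y/2}$, $\kappa_y=t^{y/2}+t^{-y/2}$ and $s=[1]$. For $y$ prime to $2n$ define
\[E_y=\frac1{s^2[y]}\quad\text{if }\varepsilon=-1,\qquad\qquad E_y=\frac{\kappa_y}{s[y]^2}\quad\text{if }\varepsilon=1.\]
Expressions with a pole at $t=1$ are given the value $0$ there. The detection of these bordism groups by $\eta$ invariants is known, see \cite{BGS,Hs}. We prove the form we need.

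\begin{lem}\label{bordism}
a) $E$ is injective on $\Omega$.

b) $E(\Omega)$ is finite, and lies in $\Z E_1+\Z E_y$ for some $y\equiv1\bmod4$ prime to $2n$.

c) If $\varepsilon=-1$ and $n\ge2$ then $4E_1\ne0$. If $\varepsilon=1$ and $n\ge4$ then $E_1\neq0$.
\end{lem}

\begin{proof}
Let $L$ be the flat line bundle on $N/G$ defined by $t$, and let $z=c_1(L)$. If $n$ is odd or $\varepsilon=1$, then $N/G$ is spin. Otherwise it is spin$^c$ with determinant $L$. The groups $\Omega_5^{\rm Spin}(\C P^\infty)$ and $\Omega_5^{{\rm Spin}^c}$ vanish \cite{St}, so $(N/G,L)$ bounds some $(V,L)$ with the same structure.

Extend the trivialization of $L^n$ on $N/G$ to a transverse section over $V$, with zero set $K^4$. Its $n$th roots define a $G$-cover of $V\setminus K$. So $N$ is bordant to the circle bundle $S(L|_K)$, with $G\subset S^1$. The manifold $K$ is spin if $\varepsilon=1$, and spin$^c$ with determinant $L$ if $\varepsilon=-1$. The class of $N$ depends only on the class of $K$ in $\Omega_4^{\rm Spin}(\C P^\infty)$ or $\Omega_4^{{\rm Spin}^c}$. Both groups are isomorphic to $\Z^2$ and are detected by $z^2$ and $p_1$.

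a) Consider the relative characteristic numbers
\[\alpha=z^3[V]=z^2[K]/n,\qquad \beta=zp_1[V]=(p_1+n^2z^2)[K]/n.\]
If $E(N)=0$, the index theorem shows that $m^3\alpha/6-m\beta/24$ is an integer. This holds for all $m\in\Z$ in the spin case, and for all $m\in\frac12+\Z$ in the spin$^c$ case. Thus $(\alpha,\beta)$ lies in the lattice spanned by $(1,4),(0,24)$, respectively by $(2,2),(0,48)$. A hypersurface of degree $d$ in $\C P^4$ has numbers $(d,d(5-d^2))$, so these lattices are generated by the degrees $1,3$, respectively $2,4$. After adding closed manifolds to $V$ we may therefore assume $\alpha=\beta=0$. Then $K$ bounds, and so does $N$.

b) The ring $\Z[s^2]$ consists of the symmetric Laurent polynomials in $t$. Let $\mathcal E=\Z[s^2]E_1$. Since $s^4E_1=0$, this group is generated by $E_1$ and $s^2E_1$. The identity
\[\frac{2n}{t-1}=\sum_{j=0}^{n-1}(2j-n+1)t^j\]
shows that $\mathcal E$ is finite and that $2ns^2E_1=0$.

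We may take $K$ simply connected and $z$ primitive, so that $S(L|_K)$ has only one spin structure. Apply the fixed point formula to the disc bundle. When $\varepsilon=1$, use the spin$^c$ structure given by its complex fibers and discard the integer $\hat A(K)/2$. Up to sign, the result for $\varepsilon=-1$ and for $\varepsilon=1$ is
\[z^2[K]\,E_1+\left(\tfrac{z^2}8-\tfrac{p_1}{24}\right)[K]\,s^2E_1,\qquad\text{respectively}\qquad \tfrac12z^2[K]\,E_1+\tfrac12\hat A(K)\,s^2E_1.\]
The coefficients are integers. For even $n$ the other lift multiplies this by $t^{n/2}$, which agrees with $[n+1]/s\in\Z[s^2]$ where $t\neq1$. Hence $E(\Omega)\subset\mathcal E$.

Choose $y\equiv5\bmod72$ with $y\equiv2\bmod p$ for each prime $p\ge5$ dividing $n$. Then $y$ and $q=(y^2-1)/24$ are prime to $2n$. If $y\bar y\equiv1\bmod 2n$ then $s/[y]=[y\bar y]/[y]\in\Z[s^2]$, so $E_y\in\mathcal E$. Modulo $s^4$ we have
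\[[y]/s=y(1+qs^2),\qquad \kappa_y/\kappa_1=1+3qs^2.\]
Therefore $yE_y=(1-qs^2)E_1$ if $\varepsilon=-1$, and $y^2E_y=(1+qs^2)E_1$ if $\varepsilon=1$. In both cases $\Z E_1+\Z E_y$ contains $qs^2E_1$. It thus contains $s^2E_1$ and equals $\mathcal E$.

c) It suffices to find a value which is not an algebraic integer. Where $t$ has odd prime order $p$, the number $s$ is a non-unit dividing $p$ and $\kappa_1$ is a unit. Otherwise $n$ is a power of $2$. Then $4/s^3=\pm i/2$ at $t=-1$, and $\kappa_1/s^3=\pm i/2$ at $t=i$.
\end{proof}

\section{Paths of metrics and the main theorems}\label{paths}

\subsection{Configurations}
Let $P$ be a polygon with sides labeled alternately $a$ and $b$, and let $R$ be a rotation of order $n$ preserving the labels. Form $X^4$ from $P\times S^1_a\times S^1_b$ by collapsing over each side the circle with that label. Then $X$ is simply connected and spin. The spheres lying over the sides, the \emph{side spheres}, generate $H_2(X)$. We call $X$ a \emph{background} if it is given a smooth $R$-invariant metric
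\[g_P+f_a^2d\theta_a^2+f_b^2d\theta_b^2\]
with $\Ric>0$ which has constant curvature $1$ near the vertices. We fix small round balls about the vertices and call them \emph{caps}.

For $x=(x_a,x_b)\in\Z^2$ with $\gcd(x_a,x_b,n)=1$, the isometry
\[\tau_x=\left(R,\ e^{2\pi ix_a/n},\ e^{2\pi ix_b/n}\right)\]
generates a free $G$ action on $X$. Near the torus over the center of $P$ it is the time $2\pi/n$ map of the circle action with weights $(1,x_a,x_b)$. Lifting this flow defines $\hat\tau_x$. The lift depends only on $x \bmod 2n$, and $\hat\tau_x^n=(-1)^{1+x_a+x_b}$.

The quotient $Y_a=X/S^1_a$ is a 3-sphere with some balls removed. The $a$-sides give its boundary spheres. The $b$-sides give arcs joining them, which we call the \emph{axis}. An \emph{$a$-configuration} consists of
\begin{itemize}
\item finitely many free $G$-orbits in the interior of $Y_a$, called \emph{holes}, and
\item a $G$-equivariant principal circle bundle over the complement $Y$ of small balls about these points.
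\end{itemize}
Let $H^5$ be the associated disc bundle over $Y$, with corners rounded, and let $Z=\partial H$. Thus $Z$ is the circle bundle with its fibers over $\partial Y$ collapsed. The boundary of a removed ball is a sphere in $Z$, and its self-intersection number is the \emph{charge} of the hole. We always have one hole of charge $2$ and some number of \emph{neutral} holes, of charge $0$. Then $H$ and $Z$ are simply connected and spin, and $H_2(Z)\to H_2(H)$ is onto.

The configuration is \emph{standard of weight $x$} if all holes lie in the caps and, outside the caps, the bundle is identified with $X\to Y_a$ so that $\tau$ acts as $\tau_x$. Then $Z$ differs from $X$ only inside the caps. We define $b$-configurations symmetrically, and every statement below has a symmetric version.

A \emph{path} is a smooth family $\mathcal Z\to[0,1]$ of closed Riemannian $G$-manifolds with $\Ric>0$. It is a \emph{loop} if its ends are identified by an equivariant isometry. All our loops preserve $\hat\tau$. The next two theorems are proved in Section \ref{metrics}.

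\begin{thm}\label{moves}
There is a background $X_0$ with $2n$ sides. Every configuration on any background has a nonempty class of \emph{associated} Ricci positive metrics on $Z$, any two of which are joined by a path of circle invariant metrics. Each of the following operations is realized by a path between associated metrics.
\begin{itemize}
\item[1)] \emph{Motion.} Move the holes by an equivariant isotopy, carrying the bundle along.
\item[2)] \emph{Conversion.} In a standard $a$-configuration, cut $Z$ along the boundaries of the caps. Reglue equivariantly by a path in $SO(4)$ from the identity to $\sigma(z_a,z_b)=(z_b,z_a)$. The result is a standard $b$-configuration of the same weight.
\item[3)] \emph{Absorption.} Regard a neutral hole on the axis as part of a new background with $2n$ more sides.
\item[4)] \emph{Twist.} This is a loop whose monodromy is supported near the spheres of the charged hole, and acts on $H_2(Z)$ by the reflections in these spheres.
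\end{itemize}
\end{thm}

For a loop $\ell$, let $\xi(\ell)$ and $E(\ell)$ be the invariants of its mapping torus. We traverse the loop slowly, so that the mapping torus has positive scalar curvature. Then $\xi(\ell^{-1})=-\xi(\ell)$, and conjugate loops have the same invariant.

\begin{thm}\label{closing}
Let $\gamma$ be a path between associated metrics of two configurations, and suppose that $G$ acts freely on their disc bundles $H_\pm$. Then
\[N(\gamma)=H_-\cup\mathcal Z\cup H_+\]
has an invariant metric with $\Ric>0$. These metrics can be chosen so that inserting a loop $\ell$ anywhere in $\gamma$ adds $\xi(\ell)$ to $\xi(N(\gamma))$.
\end{thm}

The manifold $N(\gamma)$ is simply connected, and $H_2(Z)\to H_2(N(\gamma))$ is onto by Mayer--Vietoris. For an $a$-configuration, $G$ acts freely on $H$ if $x_b$ is prime to $n$.

\subsection{The charged hole}
We work on $X_0$, with all holes in the caps at one orbit $Gv$ of vertices. Neutral holes are said to \emph{rest} when they lie in these caps, close to the boundary of the orbit space and off the axis.

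For a standard configuration, let $e\in H_2(Z)$ be the sphere about one point of the charged hole. Let $e^*$ be the sphere lying over an arc in the cap from there to $\partial Y_a$. Then $e\cdot e=2$ and $e\cdot e^*=\pm1$, and $e^*$ bounds in $H$. We have an orthogonal splitting
\begin{equation}\label{split}H_2(Z)=H_2(X_0)\oplus\left(\Z[G]e+\Z[G]e^*\right),\end{equation}
which is preserved by conversions, as are $e$ and $e^*$.

\begin{lem}\label{turn}
There are motions of the charged hole, called \emph{turns}, from a standard $a$-configuration of weight $x$ to those with the same holes and weights $x'=(x_a\pm2x_b,x_b)$. They carry $\hat\tau_x$ to $\hat\tau_{x'}$. Modulo $H_2(X_0)$, they carry $e^*$ to $\pm ue^*$ for some $u\in G$.
\end{lem}

\begin{proof}
Let $v'$ be the other end of the $b$-side at $v$. Move the hole along this part of the axis into the cap at $v'$. The given trivialization is now defined away from the segment joining $v$ to the hole, and the translates of that segment. It winds twice around them.

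Replace $\theta_a$ by $\theta_a\pm2\theta_b$. Since $G$ permutes the $b$-sides transitively, one choice of sign removes these singularities and creates new ones only on the short segments from the hole to $Gv'$. The configuration is standard again. The change of coordinates turns the weights $(1,x)$ into $(1,x')$. The old and new spheres $e^*$ lie over the two parts of the side, so with suitable orientations they add up to the side sphere.

Finally slide the hole, together with its short segment, along the $a$-side from $v'$ to $Gv$. The reverse motion gives the other sign.
\end{proof}

Let $x^0=(1,1)$ if $\varepsilon=-1$, and $x^0=(0,1)$ if $\varepsilon=1$.

\begin{prop}\label{classes}
Consider paths made of turns and conversions which start at the standard $a$-configuration of weight $x^0$. Every element of $\Omega$ is represented by $N(\gamma)$ for such a path. Under the hypothesis of Theorem \ref{A} there is such a loop $\ell$ with $E(\ell)\ne0$. Adding resting holes does not change $E(\ell)$.
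\end{prop}

\begin{proof}
Let $y$ be as in Lemma \ref{bordism}. The following computations hold with any number of resting holes.

Suppose $\varepsilon=-1$. We convert only when both weights are prime to $2n$, so that $G$ acts freely on every disc bundle along the way. The bordism class of $N(\gamma)$ is then additive under composition of paths. A motion contributes zero, because it extends to the disc bundles and so gives a double.

Consider a conversion, at first without holes. The union of the two disc bundles is $P\times I\times S^1_a\times S^1_b$ with two collapses. The circle $S^1_a$ is collapsed over $P\times\{0\}$ and over the $a$-sides. The circle $S^1_b$ is collapsed over $P\times\{1\}$ and over the $b$-sides. These two regions are complementary $R$-invariant discs in $\partial(P\times I)$. So the union is $S^5$, with the linear action of weights $(1,x_a,x_b)$.

Holes alter this sphere only inside 5-balls about the caps, which are freely permuted. Since $\Omega_5^{\rm Spin}=0$, they do not alter the bordism class. Up to one overall sign, a conversion from $a$ to $b$ therefore contributes $1/(s[x_a][x_b])$ to $E$, and its reverse contributes the negative.

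If one weight is prime to $2n$, turns can give the other any odd value modulo $2n$. So for any integers $y_0=1,y_1,\dots,y_r$ prime to $2n$ we obtain
\[E(N(\gamma))=\pm\sum_{i=1}^r\frac{(-1)^i}{s[y_{i-1}][y_i]}.\]
Take $|y_i|=1,\dots,1,y,1,y,\dots$ and choose the signs of the $y_i$ one after another. This gives every element of $\Z E_1+\Z E_y$. Converting successively at the weights $(1,1)$, $(1,-1)$, $(-1,-1)$, $(-1,1)$ and turning back to $(1,1)$ gives a loop with $E(\ell)=\pm4E_1$.

Suppose $\varepsilon=1$. At weight $(0,y)$, a turn of the $b$-configuration does not change the weight, so it is a loop. Its mapping torus bounds the corresponding family of disc bundles. Every nontrivial element of $G$ has the same fixed set there, namely the torus traced by the zero section over the center of $P$. The normal bundle is the sum of a trivial line bundle of weight $1$ and a line bundle of weight $y$. The latter is clutched by $\theta_b\mapsto\theta_b\pm2\theta_a$, so its Chern class $z$ has degree $\pm2$. The invariant of the loop is therefore
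\[\pm\int_{T^2}\frac1{s\,(t^{y/2}e^{z/2}-t^{-y/2}e^{-z/2})}=\pm E_y.\]
Likewise there is a loop $\ell$ at weight $(0,1)$ with $E(\ell)=\pm E_1$. Turns and conversions lead through the weights $(0,1)$, $(2,1)$, $(2,y)$, $(0,y)$ modulo $2n$, from one $a$-configuration to another. Inserting powers of the two loops adds an arbitrary element of $\Z E_1+\Z E_y$ to $E(N(\gamma))$.

In both cases Lemma \ref{bordism} finishes the proof.
\end{proof}

Call a path \emph{basic} if it has no neutral holes and consists of the twist followed by a path $\gamma$ as in Proposition \ref{classes}. The twist shifts the bordism class by a fixed element, so basic paths still represent all of $\Omega$.

\begin{lem}\label{generate}
If $\gamma$ is basic, the side spheres at the standard configurations after the twist generate $H_2(N(\gamma))=\pi_2(N(\gamma)/G)$.
\end{lem}

\begin{proof}
Take $e,e^*$ just after the twist. By \eqref{split} they generate, over $\Z[G]$, the quotient of $H_2(N(\gamma))$ by the side spheres. The reflected class $e^*\pm e$ bounds in $H_-$. By Lemma \ref{turn}, $e^*$ agrees modulo side spheres with a class which bounds in $H_+$. So the quotient is zero.
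\end{proof}

\subsection{The neutral holes}
Making a neutral hole changes $Z/G$ by surgery on a circle orbit, and removes a neighborhood of a disc fiber from $H/G$. A conversion simply rotates this framed circle along with its cap. Suppose that a path $\gamma'$ becomes $\gamma$, up to backtracking, when its neutral holes are forgotten. Then $N(\gamma')/G$ is obtained from $N(\gamma)/G$ by surgery on a link $\Sigma$. The component $\Sigma_i$ is the trace of the $i$th circle, closed up by disc fibers in $H_\pm/G$.

The circle of a hole close to the boundary is \emph{small}: it bounds the small disc lying over a segment normal to the boundary. A hole which rests throughout therefore gives an unknotted component. We change $\Sigma$ by inserting two kinds of loops.

\emph{Sweeps.} Let $S$ be a side sphere, say over a $b$-side from $v_1$ to $v_2$. A point of the $i$th hole can pass from the cap at $v_1$ to the cap at $v_2$ in two ways. In a $b$-configuration $S$ is a boundary sphere, and the point can travel beside it with a small circle. In an $a$-configuration it can travel along the axis, so that its circle runs through the parallels of $S$.

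Using conversions, bring the point to $v_1$ with a small circle. Take it to $v_2$ in the second way, back to $v_1$ in the first way, and home by the route it came. Each conversion on the way back is chosen to reverse one on the way out, so all other holes merely backtrack. We keep the point away from the arcs defining $Ge^*$. Then the trace of its circle is disjoint from $Ge$ and $Ge^*$, and has class $\pm[S]$ in the first summand of \eqref{split}. This loop and its inverse add $\pm[S]$ to the class of $\Sigma_i$, and leave the other components unchanged.

\emph{Linking loops.} Let $j\ne i$. Move the $j$th hole onto the axis, absorb it, and move the other holes into the caps of the new background at $Gv$. Let a point of the $i$th hole sweep the new side sphere about a chosen point of the $j$th hole. Then undo the preparation.

The swept sphere is the belt sphere of the surgery on the $j$th circle. Push it off to a meridian sphere of that circle. This changes the loop of the $i$th circle by a homotopy, and so does not change the 5-manifold. The loop is now a loop of disjoint circles in the unsurgered manifold.

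Shrinking the meridian sphere gives a homotopy from the new link to the old one, in which $\Sigma_i$ crosses $\Sigma_j$ exactly once. So $\lambda_{ij}$ changes by $\pm u$. Any $u\in G$ is obtained by the choice of point, and either sign by inverting the loop. The other $\lambda$'s do not change. Neither do the $\mu$'s, since apart from the journey of a small circle everything happens in a ball.

\begin{prop}\label{realize}
Let $\gamma$ be basic, and let $M$ be obtained from $N(\gamma)/G$ by surgery on a link $\Lambda$ with $k_0$ components. Let $\gamma^k$ be $\gamma$ with $k$ resting holes added. For all large $k\equiv k_0\bmod2$ and every $m$, there are paths $\gamma_\pm$ with $N(\gamma_\pm)/G$ diffeomorphic to $M$ and
\[\xi_m(N(\gamma_-))\le\xi_m(N(\gamma^k))\le\xi_m(N(\gamma_+)).\]
\end{prop}

\begin{proof}
By Lemma \ref{generate} we can choose, for each $i\le k_0$, sweeps of a single hole which produce a sphere $\Sigma_i$ homotopic to $\Lambda_i$. Its isotopy class does not depend on what other neutral holes are present. Let $\Lambda'$ be given by Lemma \ref{whitney}b, and insert these sweeps in $\gamma^k$. The resulting link is homotopic to $\Lambda'$ with all $\mu_i=0$. Insert linking loops until all $\lambda_{ij}=0$. By Lemma \ref{whitney}a the resulting 5-manifold is $M$.

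It remains to give the contributions of the inserted loops to $\xi_m$ a prescribed sign. Reversing the orientation of $\Lambda$ does not change $M$, and lets us replace all the sweeps by their inverses. Take $k$ large enough for both versions. In one of them the total contribution of the sweeps has the desired sign or is zero.

Now let $\beta$ be a linking loop. Let $\beta'$ be its conjugate by a motion which exchanges the two points involved. The intersection pairing of 3-manifolds in a 6-manifold is skew, so $\beta$ and $(\beta')^{-1}$ have the same effect on $\lambda_{ij}$. Their values of $\xi_m$ are opposite. Each time a linking loop is needed, use the one whose contribution has the desired sign or is zero.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Choose a basic path $\gamma$ with $N(\gamma)$ bordant to $\tilde M$. Lemma \ref{surgery}, Proposition \ref{realize} and Theorem \ref{closing} give a Ricci positive metric on $M$. This proves Theorem \ref{B}.

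For Theorem \ref{A}, let $\ell$ be the loop of Proposition \ref{classes}. Choose $m$ such that $\xi_m(\ell)$ has distance $d>0$ from $\Z$. This distance is unchanged when resting holes are added. For $j$ a positive multiple of the order of $E(\ell)$, let $\gamma_j$ be $\gamma$ with $j$ copies of $\ell$ inserted after the twist. Then $\gamma_j$ is basic and $N(\gamma_j)$ is bordant to $\tilde M$. So $M$ is obtained from $N(\gamma_j)/G$ by surgery on a link.

For infinitely many $j$, the numbers of components of these links have the same parity. Given two such indices $j<j'$, choose one $k$ for which Proposition \ref{realize} applies to both. By Theorem \ref{closing},
\[\left|\xi_m(N(\gamma_{j'}^k))-\xi_m(N(\gamma_j^k))\right|\ge(j'-j)d.\]
Apply Proposition \ref{realize} with the sign $+$ to the larger of the two values, and with the sign $-$ to the smaller. We get two Ricci positive metrics on $M$ whose invariants differ by at least $(j'-j)d$. Since $j'-j$ can be arbitrarily large, Lemma \ref{moduli} applies.
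\end{proof}

The Corollary follows. Lens spaces $S^5/\Z_n$ are not spin for even $n$. The bundles in 2) have $\pi_1=\Z_n$, their universal covers are the circle bundles with class $d$, and the Gysin sequence determines $w_2$.

\section{Construction of the metrics}\label{metrics}

We now prove Theorems \ref{moves} and \ref{closing}. Every choice is made invariantly under the symmetries present. Parameters are taken sufficiently small or large in the order in which they appear, with locally uniform bounds, and the remaining choices form convex sets. Consequently each construction can be carried out along a compact family, and different choices give metrics joined by a path.

\subsection{Circle invariant metrics}
A \emph{triple} $(Y,h,f)$ consists of a compact manifold with boundary, a metric and a function. We require that $h$ extend evenly and $f$ oddly to smooth objects on the double. We also require that $f>0$ in the interior, and that $|df|$ be positive and locally constant on $\partial Y$. The triple is \emph{positive} if
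\begin{equation}\label{pos}\Ric_h-\nabla^2f/f>0,\qquad -\Delta f/f>0\end{equation}
on all of $Y$. Both expressions extend continuously to the boundary.

Let $\theta$ be a connection on a circle bundle over $Y$ whose curvature $\omega$ extends evenly. Collapse the fibers over $\partial Y$. The metric $h+f^2\theta^2$ has cone angle $2\pi|df|$ there, and is smooth if $|df|=1$. The horizontal, vertical and mixed parts of its Ricci tensor are
\begin{equation}\label{ric}
\begin{gathered}
\Ric_h-\frac{\nabla^2f}f-\frac{f^2}2\langle\iota_\cdot\omega,\iota_\cdot\omega\rangle,\qquad -\frac{\Delta f}f+\frac{f^2}4|\omega|^2,\\
\pm\frac f2\big(\operatorname{div}\omega+3\omega(\nabla\log f,\cdot)\big).
\end{gathered}
\end{equation}
Since $\omega$ is even, $\omega(\nabla\log f,\cdot)$ is bounded.

\begin{lem}\label{smooth}
Suppose that $h+f^2\theta^2$ has $\Ric>0$ up to the boundary and cone angles at most $2\pi$. Let $w>0$ and $K\ge0$ be even functions, with $K$ equal near each boundary component to the constant value of $|df|^{-1}-1$ on that component. Put
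\[\tilde f=f+Kf\left(1+\frac{f^2}{\zeta^2w^2}\right)^{-\delta/2}.\]
For small $\delta$ and then small $\zeta$, the metric $h+\tilde f^2\theta^2$ is smooth with $\Ric>0$.
\end{lem}

\begin{proof}
The function $\tilde f$ is odd, with $|d\tilde f|=1$ on $\partial Y$. As $\zeta\to0$ it tends to $f$ uniformly, and smoothly away from $\partial Y$. So it suffices to consider a collar on which $K$ is constant.

The function $\psi(x)=x(1+x^2)^{-\delta/2}$ is concave for $x\ge0$, and $1-\delta\le x\psi'/\psi\le1$. Hence $\tilde f=\Psi(f,w)$, where $\Psi$ is concave and homogeneous of degree one, and $\lambda=f\Psi_f/\Psi$ lies in $[1-\delta,1]$. It follows that
\begin{equation}\label{conc}
\begin{aligned}
d\log\tilde f&=\lambda\,d\log f+(1-\lambda)\,d\log w,\\
-\nabla^2\tilde f/\tilde f&\ge-\lambda\nabla^2f/f-(1-\lambda)\nabla^2w/w.
\end{aligned}
\end{equation}
By \eqref{ric}, the Ricci tensor decreases by at most $O(\delta)$ plus a term which tends to $0$ with $\zeta$.
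\end{proof}

Given a positive triple and a circle bundle, choose a connection and replace $f$ by $\ep f$. For small $\ep$, \eqref{ric} shows that Lemma \ref{smooth} applies. We call the resulting metrics \emph{associated} to the triple and the bundle. For the trivial connection, $(Y,h,\tilde f)$ is again a positive triple. So is every convex combination of $\tilde f$ and $f$.

We also use a case of Gromov's local flexibility lemma, see \cite{BH}.

\begin{lem}\label{flex}
Let $g,g'$ be Ricci positive metrics with the same 1-jet along a compact submanifold, and let $d$ be the distance to it. Let $\chi$ take values in $[0,1]$ and be supported where $d$ is small. If $d|\nabla\chi|+d^2|\nabla^2\chi|$ is small, then $(1-\chi)g+\chi g'$ has $\Ric>0$.
\end{lem}

\begin{proof}
Since $g'-g=O(d^2)$, the 2-jet of the new metric is close to the convex combination of the two 2-jets. For a fixed 1-jet, the Ricci tensor is affine in the second derivatives.
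\end{proof}

Slowly varying functions of $\log d$ provide such $\chi$. They can be chosen equal to $1$ near the submanifold, or supported in an annulus and equal to $1$ on a smaller one. Multiplying $\chi$ by a parameter in $[0,1]$ gives a path.

\subsection{Holes}
Consider the metrics
\[g_A=A^{-1}dr^2+r^2g_{S^2}+A\,d\theta^2,\qquad A=1-\frac{2m}r-\frac1r\int_0^ry,\]
where $y$ is a function of $r$. The Ricci eigenvalues are $y'/2r$ in the $r$ and $\theta$ directions, and $y/r^2$ along $S^2$. A simple zero of $A$ gives a boundary component of a triple. The choice $y=3\Lambda r^2$ is the Schwarzschild--de Sitter metric.

\begin{lem}\label{hole}
Let $(Y^3,h,f)$ be positive and let $p$ be an interior point. The triple can be changed in an arbitrarily small neighborhood of $p$ to a positive triple on the complement of a ball about $p$. Near the new boundary it is Schwarzschild--de Sitter, up to a constant factor in $f$.
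\end{lem}

\begin{proof}
Scale $f$ so that $f(p)=1$, and use normal coordinates at $p$. Write $h+f^2d\theta^2=g_0+u$, with $g_0$ flat and $u(p)=0$. Let $g_0+v=g_A$ for $m=0$ and $y=\mu r^{1/2}$. Then
\[|\partial^jv|\le C\mu r^{1/2-j},\qquad \Ric(g_A)\ge\tfrac\mu4r^{-3/2}.\]
Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $u'=(1-\chi(r/r_2))u$, so that $|\partial^ju'|\le Cr^{1-j}$ uniformly in $r_2$. Consider
\[g'=g_0+\chi(r/r_1)v+u'.\]
On $0<r\le r_1$ the terms involving both $u'$ and $v$ are $O(\mu r^{-1/2})$, so
\[\Ric(g')=\Ric(g_A)+\Ric(g_0+u')+O(\mu r^{-1/2}).\]
Choose $r_1$ so that the error is at most half of the first term. Choose $\mu$ so small that $g_0+\chi(r/r_1)v+u$ has $\Ric>0$ on $r\ge r_1$. The second term is positive for $r\ge2r_2$ and is $O(1/r)$ elsewhere. Hence $\Ric(g')>0$ for small $r_2$.

On $r\le r_2$ we have $g'=g_A$. There replace $y$ by a function with $y'>0$ for $r>0$, which equals $3\Lambda r^2$ near $0$ for some $\Lambda>0$, is unchanged near $r_2$, and has the same integral. Finally subtract $2m\chi(r/r_3)/r$ from $A$, where $y=3\Lambda r^2$ on $[0,2r_3]$ and $\Lambda r_3^2$ is small. For small $m$ this keeps $\Ric>0$. Delete the ball inside the zero of $A$ near $2m$.
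\end{proof}

A background gives the positive triple $(Y_a,\ g_P+f_b^2d\theta_b^2,\ f_a)$. We define the metrics associated to an $a$-configuration by applying Lemma \ref{hole} at the holes and taking associated metrics. Doing so in families realizes motions.

\begin{lem}\label{start}
There is a positive triple on the complement in $S^3$ of balls about $n$ equally spaced points on a great circle, invariant under $\Z_n\times O(2)$.
\end{lem}

\begin{proof}
Near each point write the round metric as $A^{-1}dr^2+r^2g_{S^2}$ with $A=1-r^2$. Define $h$ by subtracting $2m\chi(r/r_3)/r$ from $A$, with $m$ small, and deleting the ball inside the zero of $A$. Where $\chi=1$, the eigenvalues of $\Ric_h$ are $2-2m/r^3$ and $2+m/r^3$. So $\Ric_h>0$ outside the balls $r\le r_*=m^{1/3}$.

The function $\sqrt A$ satisfies \eqref{pos} for $r\le r_3$, and increases up to $r_*$. Perturb it near $r_*$ to a function $f_1$ which still satisfies \eqref{pos} and increases strictly up to some $r_1>r_*$. Fix $r_0\in(r_*,r_1)$. Let $f_2=\Phi(f_1)$, with $\Phi$ concave and nondecreasing, such that $f_2=f_1$ for $r\le r_0$ and $f_2$ is constant near $r_1$. Extend $f_2$ by this constant. Then
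\[\Ric_h-\nabla^2f_2/f_2\ge\lambda(\Ric_h-\nabla^2f_1/f_1)+(1-\lambda)\Ric_h>0,\]
where $\lambda=f_1\Phi'/\Phi\in[0,1]$. Also $\Delta f_2\le0$, and \eqref{pos} holds for $r\le r_0$. Add a small multiple of an invariant function which vanishes near the boundary and has Laplacian $-1$ outside the balls $r<r_0$.
\end{proof}

Take an associated metric for this triple and the trivial connection, and make it round near the vertices by Lemma \ref{flex}. This is the background $X_0$. The same two steps apply to any background with a neutral hole on the axis. They produce a new background, whose triple is joined to the given one by positive triples. Inserting the remaining holes and the bundle along this path realizes absorption.

\subsection{Necks and conversion}
The following is a version of the construction in \cite{CN}.

\begin{lem}\label{neck}
Let $k_c$, $0<c_0\le c\le c_1$, be a smooth family of metrics on a closed $d$-manifold, with a common volume form and $\Ric(k_c)>(d-1)c^2k_c$. Given a positive function $p(c)$, define $r$ and $w$, up to scale, by
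\[dw/dr=c,\qquad d\log w/dc=-p.\]
Suppose that $p$ equals a sufficiently large constant $L$ on an interval outside which $k_c$ is locally constant. Then $dr^2+w^2k_c$ has $\Ric>0$.
\end{lem}

\begin{proof}
We have $w''=-c/(pw)<0$, which settles the part where $k_c$ is constant. Elsewhere $\partial_rk=O(1/Lw)$ and $\partial_r^2k=O(1/Lw^2)$, and $\partial_rk$ is trace free. Thus
\[w^2\Ric(\partial_r,\partial_r)=-d\,ww''-\tfrac14w^2|\partial_rk|^2=\frac{d\cdot c}L-O(L^{-2}).\]
In an orthonormal frame the mixed entries of $w^2\Ric$ are $O(1/L)$. The tangential block is $\Ric(k_c)-(d-1)c^2+O(1/L)$. For large $L$ this matrix is positive definite.
\end{proof}

Any warped collar $dr^2+w^2k$ with $w'>0>w''$ has the form in the lemma. We can therefore join two such collars, of slopes $c_1>c_0$, by matching $p$ near the ends and rescaling one side.

Now take a standard $a$-configuration. Just outside each cap choose a round annulus $r_0\le r\le r_1$, on which $f_a=\sin r\cos s$ and $f_b=\sin r\sin s$. In forming an associated metric, take the connection trivial and $K=1/\ep-1$ outside the caps. Take $w$ to be a torus invariant function on $X$ equal to $\sin r$ near the annuli. After renaming $\zeta$, the metric outside the caps is $g(\ep,1)$, where
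\begin{gather*}
g(\ep_a,\ep_b)=g_P+w^2\Phi_{\ep_a}(f_a/w)^2d\theta_a^2+w^2\Phi_{\ep_b}(f_b/w)^2d\theta_b^2,\\
\Phi_{\ep}(x)=\ep x+(1-\ep)x(1+x^2/\zeta^2)^{-\delta/2}.
\end{gather*}

For small $\delta$, all the smooth metrics $g(\ep_a,\ep_b)$ with $\ep_a,\ep_b\in(0,1]$ have $\Ric>0$. Indeed, the Ricci tensor of the background has the blocks
\[\Ric_P-\frac{\nabla^2f_a}{f_a}-\frac{\nabla^2f_b}{f_b},\qquad -\frac{\Delta f_i}{f_i}-\langle d\log f_a,d\log f_b\rangle\quad(i=a,b).\]
The quantities $\nabla^2f_i/f_i$ and $\langle d\log f_a,d\log f_b\rangle$ are components of the curvature of $X$. The quantities $\nabla^2w$ and $\langle d\log f_i,dw\rangle$ are components of the Hessian of $w$ on $X$. All are bounded, so by \eqref{conc} the Ricci tensor decreases by at most $O(\delta)$.

On the annuli $g(\ep_a,\ep_b)=dr^2+\sin^2r\;k(\ep_a,\ep_b)$, where
\[k(\ep_a,\ep_b)=ds^2+\Phi_{\ep_a}(\cos s)^2d\theta_a^2+\Phi_{\ep_b}(\sin s)^2d\theta_b^2.\]
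By \eqref{conc} these metrics on $S^3$ have sectional curvature at least $(1-\delta)^2$. We take $1-\delta>\cos r_0$.

The volume of $k(\ep_a,\ep_b)$ is symmetric and strictly increasing in both variables. Let $V$ be its value at $(\ep,1)$. The part $\mathcal D$ of $[\ep,1]^2$ where the volume is at least $V$ is a disc. It is bounded by two sides of the square meeting at $(1,1)$, and by a level arc from $(\ep,1)$ to $(1,\ep)$. Scale each metric in $\mathcal D$ down to volume $V$, which only increases its curvature. Reparametrize $s$ so that it has the volume form of the round metric of volume $V$.

By Lemma \ref{neck}, any path in $\mathcal D$ from $(\ep,1)$ to a point $q$ of the level arc now gives a neck with slopes $c_1=\cos r_0$ and $c_0=\cos r_1$. This neck joins the given inner piece $r\le r_0$ to the outer metric $g(q)$ on $r\ge r_1$. The original metric comes from the constant path.

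Deform the constant path, keeping its end on the level arc, to the path
\[(\ep,1)\to(1,1)\to(1,\ep),\]
stationary for a while at $(1,1)$. The cross sections are round there, so we can cut and reglue by the chosen path in $SO(4)$. After regluing by $\sigma$, the neck is given by the path $(1,\ep)\to(1,1)\to(1,\ep)$. Contract this path, and deform $p$ back so that the warping function is $\sin r$. We now have $g(1,\ep)$ outside the caps and the image of the old piece under $\sigma$ inside. This is a metric associated to the $b$-configuration, so conversion is realized.

\subsection{The twist}
Near the charged hole choose the connection with $d\theta=\pm\mathrm{vol}_{S^2}$. Before Lemma \ref{smooth} is applied, the metric on $r\le r_3$ is the case $\nu=0$ of
\begin{gather*}
g_{\nu,m}=\frac D\Pi dr^2+D\,g_{S^2}+4\nu_0^2\frac\Pi D\theta^2,\\
D=r^2-\nu^2,\qquad \Pi=(r-\nu)^2-2mr-\Lambda(r-\nu)^3(r+3\nu).
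\end{gather*}
Here $\nu_0$ is proportional to $\ep$, so we may assume that it is very small compared with $m$. We vary $\nu$ and $m$, cutting them off in $r_3\le r\le2r_3$. They stay small, so $\Ric>0$ persists on that annulus.

First raise $\nu$ to $\nu_0$. This is a small perturbation of the triple. For $\nu=\nu_0$ we have the Taub--NUT--de Sitter metric. Its Ricci eigenvalue along $S^2$ is
\[\rho=(D-r\Pi'+\Pi)/D^2,\]
and in the other two directions it is $(2-\Pi'')/2D-\rho$. Both equal $3\Lambda$, for every $m$. The convex function $\Pi$ has one zero $r_m\in(\nu_0,r_3)$, and $\rho>0$ gives $r_m\Pi'<D$ there. So the cone angle $2\pi\nu_0\Pi'/D$ is less than $2\pi\nu_0/r_m<2\pi$. We can therefore lower $m$ to any positive value, applying Lemma \ref{smooth} along the way with $K$ supported close to the boundary.

As $m\to0$ the metrics converge smoothly on $r>\nu_0$ to $g_{\nu_0,0}$. In terms of the distance $s$ from $r=\nu_0$, the limit is $ds^2+\alpha^2g_{S^2}+\phi^2\theta^2$, where $\alpha$ and $\phi$ are odd with derivative $\frac12$ at $0$. This is the quotient by $\pm1$ of a smooth $U(2)$-invariant metric on a ball in $\C^2$. By Lemma \ref{flex} we can interpolate to a round metric on a small annulus. The interpolation is compactly supported in $r>\nu_0$, so the same cutoff works for $g_{\nu_0,m}$ when $m$ is small.

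Cut along a round $S^3/\pm1$, and reglue by a path in $SO(4)$ from the identity to complex conjugation. Conjugation is an isometry of the inner piece. So the final manifold is isometric to the one we cut, and retracing the earlier steps closes the loop. The monodromy is supported in a disc bundle over the sphere $e$ and sends $e$ to $-e$. Since $e\cdot e\neq0$, it acts on homology as the reflection in $e$. This completes the proof of Theorem \ref{moves}.\qed

\subsection{The disc bundles}

\begin{lem}\label{fill}
Let $(Y^3,h,f)$ be a positive triple with a circle bundle, and let $H$ be the disc bundle. The double of $H$ has a reflection invariant metric with $\Ric>0$. The metric induced on $\partial H$ is associated to a triple which is joined to $(Y,h,f)$ by positive triples.
\end{lem}

\begin{proof}
Let $h_\partial$ be the metric of $\partial Y$ and $K_\partial$ its curvature. Fix $\beta$ with $\beta^2>16(1+\max|K_\partial|)$. A metric $d\rho^2+\alpha^2h_\partial+\phi^2d\theta^2$ has $\Ric>0$ whenever
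\begin{equation}\label{class}
\tfrac12\le\alpha\le1,\quad -1\le\alpha'\le0,\quad \alpha''\le-\beta^2/4,\quad \phi'>0,\quad\phi''\le0.
\end{equation}
These conditions are convex in $(\alpha,\phi)$ and invariant under scaling $\phi$. Near each boundary component, scale $f$ to remove the cone angle and apply Lemma \ref{flex} to the resulting smooth 4-dimensional metric. We may thus assume that on a thin collar $s\le2s_1$
\[h=ds^2+\cos^2(\beta s)h_\partial,\qquad f=\mathrm{const}\cdot\sin(\beta s).\]
There $-\nabla^2f/f=\beta^2h$, and \eqref{class} holds.

\emph{The base.} On $B_0=Y\times[-\frac\pi2,\frac\pi2]$ put
\[g_B=dt^2+u^2h,\qquad u=1+\iota t^2,\qquad F_0=(uf)^{1-\vartheta}\cos^\vartheta t,\]
with $0<\iota\ll\vartheta\ll1$. Let $Q=-\nabla^2F_0/F_0$. By concavity of the weighted geometric mean,
\[Q\ge(1-\vartheta)\left(-\frac{\nabla_h^2f}f-u'^2h-\frac{u''}udt^2\right)+\vartheta\left(dt^2+uu'\tan t\;h\right).\]
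Also $\Ric(g_B)=\Ric_h+O(\iota)$, and $uu'\tan t\ge0$ tends to infinity at both ends. Hence $\Ric(g_B)+Q>0$ and $\operatorname{tr}Q>0$ in the interior. Moreover $Q>0$ and $dF_0\ne0$ near $\partial B_0$.

For small $\delta$ let $B=\{F_0\ge\delta\}$ and $F=(F_0^2-\delta^2)^{1/2}$. Then
\[-\nabla^2F/F\ge\lambda Q,\qquad\lambda=F_0^2/F^2\ge1.\]
Outside the region near $\partial B_0$ where $Q>0$, we have $\lambda\to1$ uniformly as $\delta\to0$. So $(g_B,F)$ satisfies \eqref{pos} in the interior of $B$.

\emph{The total space.} Consider the smooth closed hypersurface
\[N=\{|z|^2=\ep^2(F_0^2-\delta^2)\}\subset B_0\times\C.\]
With $\phi=\ep F$, its metric is $g_B+d\phi^2+\phi^2d\theta^2$. Over any compact subset of the interior of $B$ it has $\Ric>0$ for small $\ep$.

Put $W^2=1+|d\phi|^2$. The second fundamental form of $N$ is $1/(\phi W)$ on the circle direction, and $-\nabla^2\phi/W$ on its orthogonal complement. It is positive definite near and over $\partial B$. Let a tangent vector of $N$ project to $v\in TB_0$. In the Gauss equation for its Ricci curvature, the ambient curvature contributes $O(|v|^2)$. The second fundamental form contributes a positive definite form, whose value is at least
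\[\frac{-\nabla^2\phi(v,v)}{\phi W^2}\ge\frac{Q(v,v)}{\lambda^{-1}+\ep^2|dF_0|^2}.\]
Since $\lambda^{-1}$ vanishes on $\partial B$, this dominates on a fixed neighborhood of $\partial B$ for all small $\ep$. So $N$ has $\Ric>0$, and $(B,\ g_B+d\phi^2,\ \phi)$ is a positive triple.

Pull back the bundle and a connection from $Y$, and take an associated metric invariant under $t\mapsto-t$. The function $F_0$ decreases with $|t|$, so the half $t\ge0$ is $H$ with its corners rounded. The metric on its boundary is obtained by the same procedure from the triple induced on $\{t=0\}$. It remains to join that triple to $(Y,h,f)$ by positive triples.

\emph{The boundary.} On the collar in $\{t=0\}$, the function $F$ is concave and increasing in $s$, and vanishes at some $s_0>0$. Let $\rho$ be the distance from the boundary, so that $d\rho=Wds$. Then $\phi$ is concave and increasing in $\rho$. For $\alpha=\cos\beta s$ we have
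\[-\frac{d^2\alpha}{d\rho^2}=\beta^2\cos(\beta s)\,W^{-2}+\frac\beta2\sin(\beta s)\,\frac{d}{ds}W^{-2},\qquad W^{-2}=\frac{q}{q+\ep^2}.\]
Here $q=(dF/ds)^{-2}$ is smooth and increasing, with a simple zero at $s_0$. Both terms are nonnegative. The first is at least $\beta^2/4$ where $q\ge\ep^2$, and the second is of order $\ep^{-2}$ where $q\le\ep^2$. Thus \eqref{class} holds.

Identify the two triples by the distance from the boundary. As $\vartheta,\delta,\ep\to0$ we have $\rho-s\to0$ uniformly, and $(h+d\phi^2,F)\to(h,f)$ smoothly outside $\rho\le s_1/2$. Interpolate $(\alpha,F)$ and $(\cos\beta\rho,f)$ linearly on $\rho\le s_1$, and extend by a small deformation elsewhere. This is a path of positive triples, by convexity of \eqref{class} on the collar and by openness of \eqref{pos} outside it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closing}]
Give the doubles of $H_\pm$ the metrics of Lemma \ref{fill}. Extend $\gamma$ at both ends to the boundary metrics $k_\pm$. The boundaries are totally geodesic, so by Lemma \ref{flex} we may assume that the metrics near them are $dr^2+\cos^2r\;k_\pm$.

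By scaling and Moser's theorem we may assume that all metrics along the path have the same volume form. Parametrize the path by $c\in[c_0,c_1]$, with $c_1$ so small that the hypothesis of Lemma \ref{neck} holds. Cut $H_-$ slightly before its boundary, where the slope of the warping function is $c_1$. Extend $H_+$ slightly into its double, to where the slope is $c_0$. Lemma \ref{neck} joins the two pieces with $\Ric>0$.

In the coordinate $\varrho=\int dr/w$ the neck is $w^2(d\varrho^2+k_c)$, and $k_c$ varies arbitrarily slowly with $\varrho$ when $L$ is large. Replacing $\cos r$ by a concave function which becomes constant gives metrics of positive scalar curvature on $H_\pm$ with product collars. These depend only on the ends of $\gamma$. If the constant parts of the neck are long enough, our metric is conformal to the union of these two metrics and the cylinder $d\varrho^2+k_c$. Conformal metrics of positive scalar curvature are joined by a path of such metrics. So we may compute $\xi$ from this union.

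Inserting a loop now amounts to cutting $N(\gamma)$ and the mapping torus along long product necks with the same cross section $(Z,k)$, and regluing crosswise. A bordism between the two results is the union of two pieces. One is the product of an interval with the complement of the necks. The other is $(Z,k)\times O$, where $O$ is a right angled octagon with product collars. If $O$ is scaled up enough, this bordism has positive scalar curvature. The action on it is free, so $\xi$ increases by $\xi(\ell)$.
\end{proof}

\end{document}
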